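\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[cm]{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\VF}{\mathrm{VF}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\gsk}{\mathbf{K}_+}
\newcommand{\isp}{\mathrm{I_{sp}}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\alg}{\mathrm{ac}}
\newcommand{\sub}{\subseteq}
\newcommand{\mi}{\smallsetminus}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\vv}{val}
\DeclareMathOperator{\vrv}{vrv}
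\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Hrushovski--Kazhdan integration in positive residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry out all three steps of the Hrushovski--Kazhdan construction in residue characteristic $p>0$. Over a perfect henselian base field $F$, the lifting map induces an isomorphism $\gsk\RV[*]/\isp\cong\gsk\VF_*$ if and only if $F$ is tame of characteristic $p$. The integration homomorphism in the opposite direction exists over every nontrivially valued base field, mixed characteristic included. It follows that birational types specialize in smooth proper families, up to purely inseparable extension, in every dimension. Neither resolution of singularities nor weak factorization is used.
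\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The integration theory of Hrushovski and Kazhdan~\cite{HK} compares two categories of sets definable in an algebraically closed valued field. The category $\VF_*$ is attached to the field itself, and the category $\RV[*]$ to the sort $\RV=\VF^\times/(1+\MM)$. Taking preimages under the quotient map $\rv$ gives a lifting map $\LL$ from the objects of the second category to those of the first. The comparison has three steps.
\begin{itemize}
\item \emph{Step 1.} Every object of $\VF_*$ is isomorphic to a lift.
\item \emph{Step 2.} Isomorphic objects have isomorphic lifts. Hence $\LL$ induces a surjective homomorphism $\gsk\RV[*]\to\gsk\VF_*$ of Grothendieck semirings.
\item \emph{Step 3.} The kernel is the congruence $\isp$ generated by the bijection between $1+\MM$ and $\MM$.
\end{itemize}
The main theorem of Yin's paper~\cite{Yin} consists of Steps 1 and 2 in pure characteristic $0$, and Step 3 is in~\cite{Yin2}. Stout and Vermeulen~\cite{SV} have extended the theory to Hensel minimal fields, again of pure characteristic $0$. They ask what happens in mixed characteristic, and point out that the inverse of Frobenius does not lift there.

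We remove the hypothesis on the characteristic and determine over which fields the three steps hold. Parameters come from a nontrivially valued field $F$. Passing to the perfect closure of its henselization does not change the definable sets, so the assumptions on $F$ in the first theorem are only a normalization.

\begin{thm}\label{main}
Let $F$ be perfect and henselian, of residue characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item $\LL$ induces a surjective homomorphism $\gsk\RV[*]\to\gsk\VF_*$;
\item $\LL$ induces an isomorphism $\gsk\RV[*]/\isp\to\gsk\VF_*$;
\item $F$ has characteristic $p$ and is tame.
\end{enumerate}
\end{thm}

For example, (3) holds for all algebraically closed $F$ of characteristic $p$, and for $\mathbb F_p((t^{\mathbb Q}))$. The integral itself needs no hypothesis.

\begin{thm}\label{main:int}
For every nontrivially valued field $F$ of residue characteristic $p>0$ there is a surjective semiring homomorphism
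\[
\textstyle\int:\gsk\VF_*\longrightarrow\gsk\RV[*]/\isp
\]
such that $\int\LL\mathbf U=[\mathbf U]$ for every object $\mathbf U$ of $\RV[*]$.
\end{thm}

For an algebraically closed field $k_0$, let $\mathbf K^{\mathrm{uh}}(k_0)$ be the Grothendieck ring of constructible sets over $k_0$ up to bijections definable in the language of rings. This is the Grothendieck ring of varieties modulo universal homeomorphisms.

\begin{cor}\label{main:vol}
Let $F$ be algebraically closed, with valuation ring $\OO_F$ and residue field $k_F$ of characteristic $p$.
\begin{enumerate}
\item There is a ring homomorphism $\Vol:\mathbf K(\mathrm{Var}_F)\to\mathbf K^{\mathrm{uh}}(k_F)$ that sends the generic fibre of every smooth proper $\OO_F$-scheme to its special fibre.
\item If two smooth proper $\OO_F$-schemes with connected fibres have birational generic fibres, then the function fields of their special fibres have $k_F$-isomorphic perfect closures. In particular, a good reduction of a stably rational variety is unirational.
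\end{enumerate}
\end{cor}

In pure characteristic $0$, specialization of stable birational types and of birational types is due to Nicaise--Shinder~\cite{NS} and Kontsevich--Tschinkel~\cite{KT}. Our deduction of the corollary from the integral follows \cite{HK,NP,NO}.

The special bijections of~\cite{Yin} translate by definable centres of balls. Wild ramification destroys such centres, and it prevents finite sets from injecting into $\RV^m$. We replace special bijections by towers of Galois covers fibred in curves, as in de Jong's alterations~\cite{dJ}.

The paper proceeds as follows. Section~\ref{s:prelim} fixes notation. Section~\ref{s:curves} cuts curves into discs, in families. For a single curve this is a form of semistable reduction, and a closely related structure theorem is proved by Ducros and Loeser~\cite{DL}. Section~\ref{s:step1} contains Step 1, whose core is that certain wild quotients of polydiscs are polydiscs. Its starting point is the criterion for groups of order $p$ of Kir\'aly--L\"utkebohmert~\cite{KL}; see also~\cite{Wew}. Extracting $p$-th roots on the base of a curve fibration is an idea of Temkin~\cite{Tem}, and the final descent is a variant of the tame descent of polydiscs in \cite{Duc,DL}. Section~\ref{s:step2} contains Step 2. Sections~\ref{s:int} and~\ref{s:fubini} construct iterated integrals and prove Fubini's theorem, in equal and mixed characteristic at once. The reduction to a transposition of two variables is the plan of~\cite{HK}; the treatment of wild covers of the plane is the new part. Section~\ref{s:end} completes the proofs.

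We do not treat volume forms or extra parameters from the value group. We do not compute the kernel of $\int$ when Theorem~\ref{main}(3) fails, and we do not know whether the perfect closures in Corollary~\ref{main:vol}(2) can be omitted.

\section{Preliminaries}\label{s:prelim}

\subsection{Definable sets}
We work in a sufficiently saturated algebraically closed valued field $\VF$, with valuation $\vv$, value group $\Gamma$, valuation ring $\OO$, maximal ideal $\MM$ and residue field $k$ of characteristic $p>0$. Put $\rv(0)=\infty$ and $\RV_\infty=\RV\cup\{\infty\}$, and let $\vrv:\RV\to\Gamma$ be the induced map. Every element of $\RV$ has a unique $p$-th root. The set $V_\gamma=\vrv^{-1}(\gamma)\cup\{\infty\}$ is a one-dimensional $k$-vector space. We write $\RV^{>\gamma}$ and $\RV^{(\gamma,\delta)}$ for preimages of intervals. A ball \emph{next to} a nonempty finite set $Z\sub\VF$ is a maximal open ball disjoint from $Z$.

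``Definable'' means $F$-definable. The letter $E$ denotes a small field containing $F$, and $E^\alg$ its algebraic closure. A polynomial is \emph{homogeneous at} $t\in\RV^n$ if its monomials have the same value on $\rv^{-1}(t)$. Then $t$ is a \emph{residue root} if the polynomial has a larger value there.

The following are standard consequences of quantifier elimination, which holds in all characteristics~\cite{YinQE}.
\begin{itemize}
\item[(D1)] If $W\sub\VF^n\times\RV_\infty^m$ is $E$-definable, then the fibre $W_a$ depends only on the elements $\rv(g(a))$ for finitely many polynomials $g$ over $E$. If $n=1$, it is constant on the balls next to some finite set. If $n=0$, then $W$ is $\rv(E)$-definable.
\item[(D2)] An element of $\VF$ that is algebraic over $E\cup\RV$ lies in $E^\alg$.
\item[(D3)] Algebraic closure over $E$ is a pregeometry on $\RV$. A tuple $t$ is dependent if and only if it is a residue root of a nonzero polynomial over $E$ homogeneous at $t$. If $t$ is algebraic over $E(a)$, then $\dim(t/E)\le\operatorname{tr\,deg}(a/E)$.
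\item[(D4)] Finite subsets of $\RV_\infty^m$ are coded by tuples from $\RV_\infty$.
\item[(D5)] A nonempty subset of $\RV_\infty^m$ definable over a tuple $t$ from $\RV_\infty$ has a point algebraic over $t$.
\end{itemize}
For (D4), sort the tuples by their values and take symmetric functions. For (D5), lift a basis of $t$ to a tuple $a$ and work in the model $F(a)^\alg$.

A perfect henselian field $F$ is \emph{tame} if its absolute ramification group is trivial~\cite{Kuh}. That group is the kernel of the Galois action on $\rv(F^\alg)$. So $F$ is tame if and only if every element of $F^\alg$ is definable over $F\cup\rv(F^\alg)$.

\subsection{The categories}
An object of $\VF_*$ is a definable subset of some $\VF^l\times\RV_\infty^m$ that admits a definable finite-to-one map to some $\VF^n$. An object of $\RV[n]$ is a definable pair $(U,f)$ with $U\sub\RV_\infty^m$ and $f:U\to\RV^n$ finite-to-one. In both cases the isomorphisms are the definable bijections. We put $\RV[*]=\coprod_n\RV[n]$ and
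\[
\LL(U,f)=\{(a,u)\in\VF^n\times U:\rv(a)=f(u)\}.
\]
(In~\cite{Yin} the coordinates of $f$ may be $\infty$. This gives no further lifts.)

By (D3) and compactness, an object of $\RV[*]$ is, up to isomorphism, a \emph{weighted set}: a definable $U\sub\RV_\infty^m$ with a definable function $\wt:U\to\mathbb N$ of finite image such that $\dim(u/F)\le\wt(u)$ for all $u$. The congruence $\isp$ is generated by
\[
[1]_1\sim[1]_0+[\RV^{>0}]_1,
\]
where the subscripts are weights. So it is generated as an equivalence relation by \emph{blowups}. A blowup replaces a definable part $W$ of weight $j$ and dimension less than $j$ by $W$ in weight $j-1$ together with $W\times\RV^{>0}$ in weight $j$.

\subsection{Nash functions}
Let $A_d$ be the henselization of $\OO[w_1,\dots,w_d]$ at the ideal $(\MM,w)$. It is a domain, and its elements are parametrically definable functions $\MM^d\to\OO$. A \emph{Nash function} is an element of $A_d\otimes\VF$. The notion is transported to any open polydisc by translating and scaling. A map into an affine variety is Nash if its coordinates are. We use the following standard facts.
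\begin{itemize}
\item[(N1)] Every nonzero Nash function is $cf_0$ with $c\in\VF^\times$ and $f_0\in A_d\mi\MM A_d$.
\item[(N2)] Let $d=1$, and let $f-f(0)=cf_0$ as in (N1). The order $e$ of the reduction of $f_0$ is the \emph{degree} of $f$. The function $f$ maps $\MM$ onto the open ball $f(0)+c\MM$, and proper subballs to proper subballs. The preimage of an open subball is a finite disjoint union of open balls, each mapped onto it. There is a \emph{leading coefficient} $t\in\RV$, of value $\vv(c)$, such that
\[
\rv(f(s)-f(s'))=t\cdot\rv(s-s')^e
\]
for all $s$ outside a proper subball depending on $s'$. If $e=1$ this holds for all $s$. A quotient of Nash functions of one variable is Nash if it has no poles.
\item[(N3)] A Nash function with values in $\OO$ lies in $A_d$. A Nash function without zeros has constant $\rv$ and lies in $\VF^\times A_d^\times$; we call it \emph{invertible}.
\item[(N4)] Nash maps are closed under composition. If $d$ elements of the maximal ideal of $A_d$ have independent linear parts modulo $\MM$, they define a bijection of $\MM^d$ with Nash inverse. An $\OO$-automorphism of $A_d$ that fixes each $w_i$ modulo an ideal is the identity modulo that ideal.
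\end{itemize}
For (N1), each element of $A_d$ comes from a smooth $\OO$-algebra with geometrically integral fibres, and such an algebra is a free module \cite[I, 3.3.1]{RG}. Fact (N2) is Weierstrass preparation. Fact (N3) follows by restricting to monomial curves and to lines, and (N4) follows from the universal property of henselization.

\begin{lem}\label{generic}
Let $f$ be a Nash map from $\MM$ onto an open ball $\gb$. If $W\sub\MM$ is parametrically definable and $f(W)=\gb$, then $W$ contains $f^{-1}(b)$ for all $b$ outside a proper subball of $\gb$.
\end{lem}
\begin{proof}
The set $W$ is a boolean combination of balls, so either $W$ or its complement lies in a proper subball of $\MM$. Now apply (N2).
\end{proof}

\begin{lem}\label{connected}
Let $V$ be a smooth variety of pure dimension $d$. Let $P_1,\dots,P_r\sub V$ be pairwise disjoint images of $\MM^d$ under finite-to-one Nash maps. Then every Nash map $\MM^e\to V$ with image in $\bigcup_iP_i$ has image in a single $P_i$.
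\end{lem}
\begin{proof}
A Nash map is specified by finitely many coefficients, through a system of equations to which Hensel's lemma applies. For data of a fixed shape the assertion is therefore a first-order sentence. Algebraically closed nontrivially valued fields of given characteristics are elementarily equivalent, so we may check it over a complete field of rank one.

There Nash maps are analytic maps on Berkovich open polydiscs. By model completeness the hypotheses hold for Berkovich points as well. A boundaryless map with finite fibres is finite at every point, and it is open if source and target are smooth of the same dimension \cite{Ber90,Ber93}. So the $P_i$ are disjoint open subsets of $V^{\mathrm{an}}$. Since the open polydisc is connected, the lemma follows.
\end{proof}

\begin{lem}\label{simple}
Suppose that $\VF$ has characteristic $p$. Let $t\in\RV^n$ be independent over $F$, and let $r\in\RV$ be algebraic over $t$.
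\begin{enumerate}
\item For some $j\ge0$ there is a $(t,r)$-definable Nash function $\rv^{-1}(t)\to\rv^{-1}(r^{p^j})$.
\item If $t'=(t_1,\dots,t_{n-1},r)$ is independent, there is a $(t,r)$-definable bijection $\rv^{-1}(t)\to\rv^{-1}(t')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Consider the nonzero polynomials $\Phi(Y,T)$ over $F$ that, for some $j\ge0$, are homogeneous at $(t,r^{p^j})$ and have it as a residue root. Choose one whose partial degrees have the least sum. It involves $T$, since $t$ is independent. By minimality it is not a polynomial in $T^p$. So $\partial\Phi/\partial T\ne0$, and by minimality again $(t,r^{p^j})$ is not a residue root of this derivative. Hensel's lemma gives the function.

(2) Argue in the same way with the tuples $(t_1,\dots,t_{n-1},t_n^{p^i},r^{p^j})$. Hensel's lemma now applies to each of the last two variables. So, for fixed values of the other variables, $\Phi=0$ defines a bijection $\rv^{-1}(t_n^{p^i})\to\rv^{-1}(r^{p^j})$. Compose it with powers of Frobenius.
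\end{proof}

\section{Some structural properties of curves}\label{s:curves}

\begin{defn}
A \emph{cover} of $\VF^n$ over $E$ is a constructible set $S\sub\VF^n\times\VF^l$ over $E$, together with a finite group $G$ that permutes the last $l$ coordinates and acts simply transitively on each fibre of $S\to\VF^n$.
\end{defn}

Fibre products of covers are covers. Given $a\in\VF^n$, any finite subset of $E(a)^\alg$ occurs among the coordinates of the points above $a$ in some cover. Indeed, take the enumerations of a finite set closed under conjugation, spread them out over a constructible set containing $a$, and use constants elsewhere. By compactness, finite algebraic data depending on $a$ can thus be chosen definably on a single cover.

Let $S$ be a cover of the line. Let $C$ be the smooth projective curve over $E^\alg$ birational to $S$, possibly disconnected, and $y:C\to\mathbb P^1$ the projection. For a large finite $Z\sub E^\alg$, call the points of $y^{-1}(Z\cup\{\infty\})$ \emph{marked}. Their complement is the part $S_Z$ of $S$ above $\VF\mi Z$. A \emph{disc} is a subset of $C$ that some rational function maps bijectively onto an open ball, with Nash inverse. Such a function is a \emph{coordinate}. By (N2), two coordinates differ by a Nash function of degree one.

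A \emph{chart} for $(S,Z)$ consists of an affine scheme
\[
\mathcal U=\spec\OO_{E^\alg}[z,z',T_1,\dots,T_l]/(zz'-\varpi,\Phi_1,\dots,\Phi_l),\qquad\varpi\ne0,
\]
on which $\det(\partial\Phi_i/\partial T_j)$ is invertible, an open immersion of its generic fibre into $C$, and elements $\kappa_0=0,\kappa_1,\dots,\kappa_r$ of $\OO_{E^\alg}$. We require that the marked points of the generic fibre are exactly the zeros of $\prod_j(z-\kappa_j)$.

Let $\gd$ be a ball next to $\{\kappa_0,\dots,\kappa_r\}$ and let $\tau\in k^l$. By Hensel's lemma, the subset of $\mathcal U(\OO)$ given by $z\in\gd$ and $\res T=\tau$ is either empty or a disc in $S_Z$ that $z$ maps onto $\gd$. In the second case write $\gd=\kappa+\rv^{-1}(t)$, with $\kappa$ one of the $\kappa_j$ nearest to $\gd$. The indices of the chart and of $\kappa$, together with $(t,\tau)$, form a \emph{name} of the disc.

\begin{prop}\label{curve}
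There are a finite $E$-definable set $Z_0$, a finite $E$-definable $G$-stable set $\mathcal Z$ of rational functions, and an $E$-definable $G$-invariant partition of $C$ into discs, called primary, with the following property. For every finite $Z$ with $Z_0\sub Z\sub E^\alg$ there are finitely many charts, with $z\in\mathcal Z$, such that
\begin{enumerate}
\item the named discs partition $S_Z$, and the preimage of each ball next to $Z$ is a finite union of them;
\item each named disc lies in a primary disc, which its function $z$ maps bijectively onto a fibre of $\rv$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a finite $E$-definable $G$-stable set of points that makes each component of $C$ a stable pointed curve. By properness of the stack of stable pointed curves~\cite{Knu}, there is a unique stable model over $\OO_{E^\alg}$. A node has an \'etale local equation $uu'=c$. The ideal $(u,u')$ defines the singular locus, so the ideal $(u,u',\sqrt c)$ is intrinsic. Blow up these ideals. The resulting model $\mathcal C$ is invariant under $G$ and under automorphisms over $E$.

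At a node of $\mathcal C$, let $z$ be a Zariski local equation of the exceptional divisor, $\varpi=\sqrt c$ and $z'=\varpi/z$. At a smooth point of the special fibre, let $z$ be an invertible \'etale coordinate and $\varpi=1$. In both cases a neighbourhood is \'etale over $\{zz'=\varpi\}$, and so has the form of $\mathcal U$ above. Finitely many such neighbourhoods cover the special fibre. Let $\mathcal Z$ consist of the conjugates of their functions $z$, extended by zero to the other components of $C$.

The primary discs are the fibres of $(\rv z,\res T)$ on the sets $\mathcal U(\OO)$. They do not depend on the choices. Above a smooth point, the primary disc is the whole fibre of the reduction map. Above a node, each function $z$ has constant $\rv$ on the discs defined by any other, by (N3).

Given a large $Z$, shrink the neighbourhood of each closed point $x$ as follows. First remove the closures of the marked points that do not specialize to $x$. Let $\kappa_1,\dots,\kappa_r$ be the values of $z$ at the remaining ones, and remove the closures of the unmarked zeros of the functions $z-\kappa_j$. These do not specialize to $x$, since $z$ is injective on the fibre of the reduction map above $x$. We obtain charts, finitely many of which cover the special fibre. The named discs are the maximal open subballs of the primary discs that contain no marked point. They partition $S_Z$ and are permuted by $G$.

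Do this first for one set $Z_1$. The images of the named discs under $y$ are open balls. They are equal or disjoint, because $G$ is transitive on fibres. By (D4) they are the fibres of an $E^\alg$-definable map to $\RV_\infty^m$. By (D1) there is a $Z_0\supseteq Z_1$ such that every ball disjoint from $Z_0$ lies in one of them.

Now let $Z\supseteq Z_0$ and let $\gb$ be next to $Z$. By (N2), $y^{-1}(\gb)$ is a finite union of open subballs of primary discs, each mapped onto $\gb$. Each of them lies in a disc $D$ named for $Z$. The open ball $y(D)$ contains $\gb$ and misses $Z$, so it equals $\gb$. This proves (1).
\end{proof}

\begin{lem}\label{discs}
Let $\gb$ be an open ball whose preimage in $S_Z$ is a finite disjoint union of discs. Then so is the preimage of every open subball. The decomposition is unique, and $G$ permutes its discs transitively. Let $D$ be one of them, with stabilizer $G_D$ and coordinate $w:D\to\MM$. Then $w\circ\sigma-w$ is invertible for $1\ne\sigma\in G_D$, the group $G_D$ is a $p$-group, and the degree of $y$ on $D$ is a power of $p$.
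\end{lem}
\begin{proof}
The first assertion follows from (N2), and uniqueness from Lemma~\ref{connected}. So $G$ permutes the discs, and their images are equal or disjoint open balls. An open ball is not a finite union of proper subballs, which gives transitivity.

The function $w\circ\sigma-w$ has no zeros, so its $\rv$ is a constant $t\neq\infty$. For $m$ prime to $p$, a telescoping sum gives $\rv(w\circ\sigma^m-w)=mt\ne\infty$. Hence $G_D$ is a $p$-group. The degree of $y$ is $|G_D|$ times an inseparable degree.
\end{proof}

We need these discs in families. Let $S$ be a cover of $\VF^{n-1}\times\VF$ over $E$. For $b$ in an $E$-definable subset of $\VF^{n-1}$, let $Z_b$ be a finite set to which Proposition~\ref{curve} applies for $S_b$ over $E(b)$. Let finitely many regular functions on $(S_b)_{Z_b}$ be \emph{listed}. We assume that these data form $E$-definable families.

\begin{lem}\label{family}
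There are a cover $B$ of $\VF^{n-1}$ over $E$, with group $G'$, and a finite set $\mathcal G$ of polynomials over $E$ as follows. Each $\beta\in B$ above $b$ definably determines charts for $(S_b,Z_b)$ and an enumeration of the listed functions. If $\psi:\MM^d\to B$ is a Nash map along which every member of $\mathcal G$ is zero or invertible, then:
\begin{enumerate}
\item the set of names at $\psi(q)$ does not depend on $q$; nor, for $\sigma\in G\times G'$, does the relation ``$\sigma$ carries the disc named $\nu$ at $\psi(q)$ to the disc named $\nu'$ at $\sigma\psi(q)$'';
\item for a name $\nu$, with $\gd=\kappa+\lambda(1+\MM)$, let $\Psi(q,w)$ be the point with $z=\kappa+\lambda(1+w)$ in the disc named $\nu$ at $\psi(q)$. Then $\Psi:\MM^{d+1}\to S$ is Nash, and so are the listed functions along $\Psi$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $b$. On the unmarked part of the generic fibre of a chart, the coordinates of $S$ and the listed functions are polynomials in $z$, $T$ and the $(z-\kappa_j)^{-1}$. Collect in one tuple their coefficients, those of the $\Phi_i$, and the elements $\varpi$ and $\kappa_j$. For a fixed shape, the required properties of this tuple are first-order. By compactness finitely many shapes suffice, and the entries may be selected definably among the coordinates of a cover $B$. Let $\mathcal G$ contain these coordinates and their differences. Add the polynomials that (D1) provides for the shape, the selection and the relations in (1). Then (1) holds.

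For (2), $\lambda$ is a constant and each $\kappa-\kappa_j$ is zero or invertible along $\psi$. So each $z-\kappa_j$ is a Nash function of $(q,w)$. It has no zeros, hence is invertible. By (N3), the functions $z$ and $z'=\varpi/z$ and the coefficients of the $\Phi_i$ lie in $A_{d+1}$. By Hensel's lemma so do the $T_i$. The assertion follows.
\end{proof}

By (D1) we may enlarge $\mathcal G$ so that any given $E$-definable subset of $B\times\RV_\infty^m$ has constant fibre along $\psi$. We do this without comment. In particular, a listed function that is zero or nowhere zero on each component of $(S_b)_{Z_b}$ will be zero or invertible along $\Psi$.

\section{$\RV$-pullbacks in characteristic $p$}\label{s:step1}

In this section $F$ is tame of characteristic $p$.

\begin{defn}
Let $P=\rv^{-1}(t)$, with $t\in\RV^d$ and coordinates $\zeta_1,\dots,\zeta_d$. Let $A\cong A_d$ be its ring of Nash functions with values in $\OO$, and let $R\ge2$ be an integer. A Nash automorphism $\sigma$ of $P$ is \emph{$R$-dominated in direction $i$} if, for some nonzero $c_\sigma\in\MM$,
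\[
\sigma\zeta_i/\zeta_i-1\in c_\sigma A^\times\qquad\text{and}\qquad\sigma\zeta_j/\zeta_j-1\in c_\sigma^RA\quad(j\ne i).
\]
\end{defn}

\begin{lem}\label{quotient}
Let a finite $p$-group $H$ act on $P$ by Nash automorphisms. Suppose that each $\sigma\ne1$ is $(3|H|-1)$-dominated in some direction. Then there are invariant Nash functions $\eta_1,\dots,\eta_d$, which are rational functions over $\mathbb F_p$ of the $\sigma\zeta_i$, such that $\eta$ is a bijection from $P/H$ onto a set $\rv^{-1}(t')$. Every invariant Nash function on $P$ is a Nash function of $\eta$.
\end{lem}
\begin{proof}
We do induction on $|H|$. The formulas below are homogeneous in each $\zeta_i$ and its conjugates, so we may scale and assume $t=(1,\dots,1)$. Let $H\ne1$, $R=3|H|-1$ and $R'=3|H|/p-1$. Then $R-p+1=pR'$ and $R'\ge2$.

By (N4), the elements $\sigma f-f$ with $f\in A$ generate the ideal $c_\sigma A$. So $\vv(c_\sigma)$ is invariant under conjugation, and $\vv(c_{\sigma\tau})\ge\min(\vv(c_\sigma),\vv(c_\tau))$. The elements with $\vv(c_\sigma)$ maximal form, together with $1$, a normal subgroup. It contains a central element $\sigma$ of order $p$. Say that its direction is $1$, and put $c=c_\sigma$. The nontrivial powers of $\sigma$ have the same direction and the same ideal. Set
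\[
\theta=\frac{\zeta_1^{p-1}}{\prod_{m=1}^{p-1}(\zeta_1-\sigma^m\zeta_1)},\qquad
\eta_1=\prod_{m=0}^{p-1}\sigma^m\zeta_1,\qquad
\eta_j=\sum_{m=0}^{p-1}\sigma^m(\theta\zeta_j)\quad(j>1).
\]
We have $\theta\in c^{1-p}A$, and $\sum_m\sigma^m\theta=1$ by Lagrange interpolation. Hence
\begin{equation}\label{eta}
\eta_1\in\zeta_1^p+\MM A,\qquad\eta_j\in\zeta_j+c^{pR'}A\quad(j>1).
\end{equation}
Let $A'$ be the henselization of $\OO[\eta]$ at $(\MM,\eta-1)$. By \eqref{eta} and Zariski's main theorem, $A$ is finite over $A'$. The map $A'\to A$ is injective, by transcendence degree. By Nakayama's lemma, $A$ is spanned over $A'$ by $1,\zeta_1,\dots,\zeta_1^{p-1}$. If $f=\sum_{m<p}a_m\zeta_1^m$ is $\sigma$-invariant, then $\sum a_mT^m-f$ has $p$ distinct roots, and so $f=a_0$. Thus $A'=A^{\langle\sigma\rangle}$, and $\eta$ is a bijection $P/\langle\sigma\rangle\to(1+\MM)^d$.

It remains to show that each nontrivial coset $\tau\langle\sigma\rangle$ is $R'$-dominated in the coordinates $\eta$. Note that $\vv(c_\tau)\le\vv(c)$, and that $\vv(c_\tau)$ is constant on the coset. If some member of the coset has direction $j\ne1$, then by \eqref{eta} and the formula for $\eta_1$ it is $R'$-dominated in the same direction.

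Otherwise every member has direction $1$, and $\tau\eta_j-\eta_j\in c_\tau^{pR'}A$ for $j>1$. We use Tate's argument \cite[IV, \S1]{Ser}. Let $f(T)=\prod_m(T-\sigma^m\zeta_1)\in A'[T]$. Then
\[
(f-\tau f)(\tau\zeta_1)=f(\tau\zeta_1)=\prod_m(\tau\zeta_1-\sigma^m\zeta_1)\in c_\tau^pA^\times.
\]
By (N4), the left side lies in the ideal generated by the $\tau\eta_j-\eta_j$. Since $pR'>p$, the element $\tau\eta_1-\eta_1$ divides $c_\tau^p$. It is therefore a unit times some $c'\in\MM$ with $\vv(c')\le p\vv(c_\tau)$. So the coset is $R'$-dominated in direction $1$.
\end{proof}

\begin{prop}\label{tower}
Let $S$ be a cover of $\VF^n$ over $F$, and $\mathcal F$ a finite set of polynomials over $F$ on $S$. There are a cover $\tilde S=S\times_{\VF^n}S'$, with group $\tilde G$, and a definable map $\tilde S\to\RV_\infty^m$ whose fibres are permuted by $\tilde G$, as follows. The stabilizer $\tilde G_P$ of each fibre $P$ is a $p$-group, and for each $R$ there are definable functions $\zeta_1,\dots,\zeta_d:\tilde S\to\VF$ such that
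\begin{enumerate}
\item $\zeta$ maps $P$ bijectively onto a set $\rv^{-1}(t)$ with $t\in\RV^d$;
\item in these coordinates, each member of $\mathcal F$ is zero or invertible on $P$, and $\zeta_i\circ\sigma$ is Nash on $P$ for all $\sigma\in\tilde G$;
\item each $\sigma\ne1$ in $\tilde G_P$ is $R$-dominated.
\end{enumerate}
\end{prop}
\begin{proof}
We do induction on $n$. If $n=0$, then $S$ is finite, and it injects definably into $\RV_\infty^m$ because $F$ is tame.

Let $n>0$. For each $b\in\VF^{n-1}$ apply Proposition~\ref{curve} to $S_b$. List the members of $\mathcal F$, the members of $\mathcal Z_b$, and the differences of the latter. Take $Z_b$ so large that they are regular on $(S_b)_{Z_b}$, and zero or nowhere zero on each component. By compactness this can be done uniformly. Let $B$ and $\mathcal G$ be given by Lemma~\ref{family}. We include among the coordinates of $B$ the coordinates of the points above $Z_b$. We also include the finite values, at the marked points, of the listed functions and of the derivatives $dz^*/dz$ for $z,z^*\in\mathcal Z_b$. The inductive hypothesis for $(B,\mathcal G)$ gives a cover $\tilde B$. Put $\tilde S=S\times_{\VF^{n-1}}\tilde B$.

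Let $P'$ be a part of $\tilde B$, with coordinates $\zeta_1,\dots,\zeta_d$. The points above $Z_b$ give finitely many sections over $P'$. We take them as parts of $\tilde S$, with the coordinates of $P'$. For each name $\nu$, we take as a part the union $P$ of the discs named $\nu$ at the points of $P'$. By Lemma~\ref{family}(1) and (D4), these parts are the fibres of a definable map to $\RV_\infty^m$ and are permuted by $\tilde G$. The stabilizers are $p$-groups by induction and Lemma~\ref{discs}. Put $\zeta_{d+1}=z-\kappa=\lambda(1+w)$. Then (1) and (2) hold by Lemma~\ref{family}(2), since $z\circ\sigma$ is listed and $\kappa\circ\sigma$ is a coordinate of $B$.

For (3), fix $1\ne\sigma\in\tilde G_P$. If $\sigma$ acts trivially on $P'$, put $\gp=0$. Otherwise let $c$ be its constant of domination on $P'$, and let $\gp$ be the radical of $c\OO$, a prime ideal. In both cases $\sigma$ acts trivially on $A_d/\gp A_d$.

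\begin{claim}
Modulo $\gp A_{d+1}$, the function $\sigma w-w$ is congruent to zero or to a constant times a unit.
\end{claim}

Choose $\mu\in\VF$ with $\rv(\mu)=\rv(z)$ on $P$. Then $\kappa/\mu\in A_d$ and $\lambda_0=\lambda/\mu\in\OO$. We have
\[
\sigma w-w=(\sigma z-z)/\lambda-(\sigma\kappa-\kappa)/\lambda.
\]
If $\lambda_0\notin\gp$, the last term lies in $\lambda_0^{-1}\gp A_d=\gp A_d$. The first term is zero or invertible, being listed. So the claim holds.

Suppose $\lambda_0\in\gp$. Then each disc of $P$ lies in a primary disc that contains a marked point $x$ with $z(x)=\kappa$. Both $z$ and $z^*=\sigma z$ map this primary disc bijectively onto $\mu(1+\MM)$. By Taylor expansion at $x$ and (N3),
\[
1+\sigma w\equiv\alpha(1+w)+\beta/\lambda\pmod{\lambda_0A_{d+1}},\qquad
\alpha=\frac{dz^*}{dz}(x),\quad\beta=z^*(x)-\sigma\kappa.
\]
By the choice of $B$, the functions $\alpha$ and $\beta$ are zero or invertible on $P'$, and $\alpha,\beta/\lambda\in A_d$. Now $\sigma$ has $p$-power order and is trivial on $A_d/\gp A_d$. Iterating the congruence shows that some $p$-power of $\alpha$ is $1$ in this ring. The ring is reduced by (N1) and has characteristic $p$, so $\alpha\equiv1$. Hence $\sigma w-w\equiv\beta/\lambda$, and the claim is proved.

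Replace $\zeta_1,\dots,\zeta_d$ by their $p^m$-th roots and keep $\zeta_{d+1}$. This enlarges the ring of Nash functions and preserves (1) and (2). It replaces $c$ by $c^{1/p^m}$ and preserves domination on $P'$.

If $\sigma w-w\notin\gp A_{d+1}$, then by the claim it is a unit times some $c'\in\MM\mi\gp$. Since $\gp\sub c'^R\OO$, the element $\sigma$ is $R$-dominated in direction $d+1$ for every $m$. If $\sigma w-w\in\gp A_{d+1}$, then $\gp\ne0$ because $\sigma$ acts freely. For large $m$ we then have $\sigma w-w\in c^{R/p^m}A_{d+1}$, and $\sigma$ is $R$-dominated in the direction it had on $P'$. One $m$ serves for all $\sigma$.
\end{proof}

An \emph{$\RV$-pullback} is a union of sets of the form $\rv^{-1}(t)\times\{r\}$, with $t$ and $r$ tuples from $\RV_\infty$. The next theorem takes the place of the contraction theorem for polynomials in \cite[Section~5]{Yin}.

\begin{thm}\label{contract}
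Given finitely many polynomials over $F$ in $n$ variables, there is a definable map $\pi:\VF^n\to\RV_\infty^m$ such that each of them has constant $\rv$ on each fibre, and each fibre $\pi^{-1}(u)$ is $u$-definably bijective with an $\RV$-pullback.
\end{thm}
\begin{proof}
Apply Proposition~\ref{tower} to the trivial cover. The images $P_0\cong P/\tilde G_P$ of the parts form a partition of $\VF^n$. Let $u'$ enumerate the values in $\RV_\infty^m$ that index the $\tilde G$-translates of $P$. Let $u$ code the set of these values, and put $\pi=u$ on $P_0$. Lemma~\ref{quotient} gives a $u'$-definable bijection $\eta:P_0\to\rv^{-1}(t)$. We must descend from $u'$ to $u$.

Call a function on $P_0$ Nash if it is Nash on $P$, or equivalently in $\eta$. This notion is invariant under automorphisms fixing $F$ and $u$. Indeed, such an automorphism carries $P$ to some $\sigma P$, and $\sigma:P\to\sigma P$ is Nash in the coordinates $\zeta$ by Proposition~\ref{tower}(2). These automorphisms induce a finite group $\Delta$ of permutations of $u'$. It acts on the $u'$-definable Nash functions on $P_0$.

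By (D2), $u'$ is algebraic over $F(a)$ for every $a\in\rv^{-1}(t)$. The same then holds for every conjugate of $u'$ over $t$, so $u'$ is algebraic over $t$. By Lemma~\ref{simple}(1), each coordinate of $u'$ other than $\infty$ has a $p$-power of the form $\rv(f)$, where $f$ is the $p$-th power of an invertible $u'$-definable Nash function. Hence the characters
\[
\chi_\delta(f)=\rv(\delta f)/\rv(f)\in k^\times\qquad(\delta\in\Delta)
\]
of the group of such $p$-th powers are distinct. By independence of characters, there are $f_1,\dots,f_{|\Delta|}$ in that group such that the matrix $(\chi_\delta(f_j))$ is invertible.

The functions $g_{ij}=\sum_\delta\delta(f_j\eta_i)$ are $u$-definable. Choose constants $c_j$ and $\lambda_i$ with the same $\rv$ as $f_j$ and $\eta_i$. A $p$-th power has no linear part. So, modulo $\MM$, the linear part of $g_{ij}/c_j\lambda_i$ is the sum of the linear parts of the functions $\delta\eta_i/\lambda_i$, with coefficients $\chi_\delta(f_j)$. Inverting the matrix, we see that these linear parts span $k^d$. By (N4), some $d$ of the $g_{ij}$ map $P_0$ bijectively onto a product of balls $c(a+\MM)$ with $a\in\OO$. Each of these balls is a fibre of $\rv$ or an open ball around $0$, hence an $\RV$-pullback.
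\end{proof}

\begin{cor}\label{step1}
Every definable $X\sub\VF^n\times\RV_\infty^l$ is definably bijective with an $\RV$-pullback. Every object of $\VF_*$ is isomorphic to a lift.
\end{cor}
\begin{proof}
Apply Theorem~\ref{contract} to the polynomials given by (D1). Then $X$ is a union of sets $\pi^{-1}(u)\times\{r\}$, and compactness gives the first assertion. If $X$ is in $\VF_*$, then by (D2) the pullback is finite-to-one over its $\VF$-coordinates. Partition it according to which of these coordinates vanish, and delete the vanishing ones. Each part is then a lift.
\end{proof}

\section{Lifting bijections from $\RV$ to $\VF$}\label{s:step2}

\begin{prop}\label{step2}
If $F$ has characteristic $p$, then isomorphic objects of $\RV[n]$ have isomorphic lifts.
\end{prop}
\begin{proof}
We may assume that the objects are $(U,f)$ and $(U,g)$. By compactness it is enough to find, for each $u\in U$, a $u$-definable bijection $\rv^{-1}(f(u))\to\rv^{-1}(g(u))$. The tuples $f(u)$ and $g(u)$ are interalgebraic. Let $t$ and $s$ be bases of them, of common length $e$. By Lemma~\ref{simple}(1) and extraction of $p$-th roots, each remaining coordinate ball has a centre that depends definably on the basic coordinates. Translating and dividing by these centres gives
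\[
\rv^{-1}(f(u))\cong\rv^{-1}(t)\times\MM^{n-e},\qquad\rv^{-1}(g(u))\cong\rv^{-1}(s)\times\MM^{n-e}.
\]
Pass from $t$ to $s$ by exchanging one element at a time, and apply Lemma~\ref{simple}(2) at each stage.
\end{proof}

\begin{prop}\label{mixed}
If $F$ has characteristic $0$, there are isomorphic objects of $\RV[2]$ whose lifts are not isomorphic.
\end{prop}
\begin{proof}
We use a form of Shioda's surface~\cite{Shi}. Let $q=p^2$ and let $V$ be given by
\[
x_1+x_1^q+x_2^qx_3+x_3^qx_2=0.
\]
Over $k$ it is \'etale over the $(x_2,x_3)$-plane. Its projective closure is smooth of degree $q+1\ge5$, so it is not ruled. Put $s=x_3^{1/q}$ and $u=x_1+x_2s$. The equation becomes $u+u^q=x_2(s-s^{q^2})$. So $(u,s)$ is a definable bijection from a dense open $U\sub V(k)$, on which $x_2x_3\ne0$, onto a dense open $U'\sub(k^\times)^2$.

By Hensel's lemma, the lift of $(U,(x_2,x_3))$ is isomorphic to the set of points of $V(\OO)$ that reduce into $U$. Let $b$ be such a point with generic residue. An isomorphism with the lift of $(U',\mathrm{id})$ would give an $a\in\VF^2$ interdefinable with $b$. In characteristic $0$ this means that $F(a)$ and $F(b)$ have the same henselization. So the residue field of $F(a_1,a_2)$ is the function field of $V$ over the residue field of $F$. It is transcendental over the residue field of $F(a_1)$. But the residue extension of a simple transcendental extension is algebraic or ruled~\cite{Ohm}. This is a contradiction.
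\end{proof}

\section{Iterated integrals}\label{s:int}

In this section and the next, $F$ is tame, of characteristic $0$ or $p$. The fields $E$ are arbitrary.

\subsection{Labels and pieces}
A \emph{label} of an open ball is an element of $\RV$ whose value is its radius. A nonempty finite $E$-definable set $Z$ is \emph{labelled} if the balls next to it are given labels in an $E$-definable way. A finite union of labelled sets can be labelled, since a ball next to the union is next to one of the sets.

\begin{lem}\label{hasse}
Let $g$ be a nonconstant polynomial over $E$, and $Z$ the set of zeros of its nonzero Hasse derivatives $g^{[i]}$, $i\ge0$. Every ball $\gb$ next to $Z$ has a label $\rv(f/f^{[N]})^{1/N}$, where $f$ is one of the $g^{[i]}$, $N$ is a power of $p$, and the quotient is evaluated anywhere on $\gb$.
\end{lem}
\begin{proof}
Let $\gc\supseteq\gb$ be the closed ball of the same radius. It meets $Z$. Let $f$ be a derivative of least degree with a zero in $\gc$, and $N$ the number of its zeros there. Rescale so that $\gc=\OO$ and $f$ has a nonzero reduction, which has degree $N$. If $\binom Ni$ were prime to $p$ for some $0<i<N$, then $f^{[i]}$ would have a zero in $\gc$. So $N$ is a power of $p$. After the rescaling both $f$ and $f^{[N]}$ are units on $\gb$, which gives the formula.
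\end{proof}

Let $D$ be a disc as in Lemma~\ref{discs}, above a ball with label $\ell$. A coordinate $w:D\to\MM$ is \emph{normalized} if the leading coefficient of $y$ is $\ell$. The degree $e$ of $y$ is a power of $p$, so the function $\rv(w(s)-w(s'))$ is the same for all normalized coordinates. This has two uses.

First, let $f$ be a Nash function of degree $e'$ on $D$. Its leading coefficient in a normalized coordinate is a canonical label of the ball $f(D)$. For $s$ outside a proper subball depending on $s'$, it equals
\begin{equation}\label{label}
\rv(f(s)-f(s'))\cdot\bigl(\ell/\rv(y(s)-y(s'))\bigr)^{e'/e},
\end{equation}
and $e'/e$ is the only exponent that makes this expression constant.

Second, let $H\le G_D$ and $N=\prod_{h\in H}w\circ h$. By Lemma~\ref{discs}, $N\equiv w^{|H|}$ modulo $\MM A_1$. Since $H$ acts freely, $N$ is a bijection $D/H\to\MM$. By Weierstrass preparation,
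\begin{equation}\label{rho}
\rho(Hs,Hs'):=\rv(N(s)-N(s'))=\prod_{h\in H}\rv(w(s)-w(hs')).
\end{equation}
So $\rho$ is a canonical function on pairs of elements of $D/H$.

\begin{defn}
An \emph{$n$-set} over $E$ is an $E$-definable set $X$, possibly imaginary, with $E$-definable maps $X\to\VF^n$ and $\wt:X\to\mathbb N$, the latter of finite image. We require that each fibre $X_a$ has an $E(a)^\alg$-definable injection into some $\RV_\infty^m$, and that its elements of weight $j$ have dimension at most $j$ over $E(a)$.
\end{defn}

By compactness, an $n$-set has a \emph{presentation}: a cover $S$ of $\VF^n$ with an $E$-definable family of injections $\iota_s:X_a\to\RV_\infty^m$, for $s\in S$ above $a$. Since $F$ is tame, (D4) shows that a $0$-set over $F$ is a weighted set, up to definable bijection.

\begin{defn}
Let $X$ be a $1$-set with a presentation. A labelled set $Z$ is \emph{admissible} if
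\begin{enumerate}
\item the preimage in $S$ of each ball next to $Z$ is a finite disjoint union of discs, and these discs are the fibres of an $E^\alg$-definable map to some $\RV_\infty^l$;
\item on each such disc, the weighted image of $\iota_s$ and the maps $\iota_{\sigma s}\iota_s^{-1}$, for $\sigma\in G$, do not depend on $s$.
\end{enumerate}
The \emph{pieces} of $X$ are the singletons above $Z$ and the sets $\{\iota_s^{-1}(r):s\in D\}$, where $D$ is such a disc and $r$ is in the image of $\iota_s$. A singleton keeps its weight. Any other piece has weight one more than its elements. The set $X/Z$ of pieces is a \emph{reduction} of $X$.
\end{defn}

By Proposition~\ref{curve} and (D1), every sufficiently large labelled set is admissible, and Lemma~\ref{hasse} provides such sets. The pieces partition $X$. The piece given by $(D,r)$ is $D/H$, where $H$ is the stabilizer of $r$ in $G_D$. So it carries the function $\rho$. The set of discs has dimension at most one, and it follows from (D4) that $X/Z$ is a $0$-set.

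If $X$ is an $n$-set, we reduce each fibre $X_b$, for $b\in\VF^{n-1}$, over $E(b)$. By compactness the choices can be made uniformly. The result is an $(n-1)$-set, again called a reduction of $X$.

\subsection{Trees}

\begin{defn}
A \emph{$\gamma$-tree} is a set $T$ with one of the following structures, defined by a finite recursion:
\begin{itemize}
\item[(T0)] $T$ is a single element, with a label in $\vrv^{-1}(\gamma)$;
\item[(T1)] $T$ is identified with $\RV^{>\gamma}\cup\{\infty\}$;
\item[(T2)] for some $\delta>\gamma$, a part of $T$ is identified with $\RV^{(\gamma,\delta)}$, and the rest is mapped onto a $V_\delta$-torsor $\Lambda$ so that the fibres are $\delta$-trees, all but finitely many of type (T0).
\end{itemize}
The elements $\infty$ arising from (T1) are the \emph{centres} of $T$. A \emph{tree map} is a definable map $T\to Y$ of $n$-sets over $\VF^n$, with a uniformly definable $0$-tree structure on each fibre. We require that the centres above $u$ have weight $\wt(u)-1$ and that the other elements have weight $\wt(u)$.
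\end{defn}

A bijection that preserves weights is a tree map, with all labels equal to $1$.

\begin{lem}\label{subdivide}
Let $N:Q\to\MM$ be a parametrically definable bijection, and put $\rho(\xi,\xi')=\rv(N(\xi)-N(\xi'))$. Let $Q$ be partitioned into the fibres of a parametrically definable map to $\RV_\infty^m$. Suppose that $N$ carries each part to a point or to an open ball with a given label. Then the set of parts is a $0$-tree whose centres are the singleton parts. Its structure is definable from $\rho$, the partition and the labels.
\end{lem}
\begin{proof}
Identify $Q$ with $\MM$. By (D1) there is a finite set $Z$ such that each ball disjoint from $Z$ lies in one part. So a closed ball or point that is a union of parts meets $Z$. For each element of $Z$, other than in the trivial case of a single part, there is a smallest such closed ball containing it. Hence there are finitely many minimal ones.

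Let $\gd$ be an open ball of radius $\gamma$ that is a union of parts. If it is one part, it is a tree of type (T0). Otherwise let $\gc$ be the smallest closed ball containing the minimal balls inside $\gd$. The parts in $\gd\mi\gc$ are the fibres of $\rho(\cdot,c)$, for any $c\in\gc$. If $\gc$ is a point, we get type (T1). If $\gc$ has radius $\delta$, its maximal open subballs form a $V_\delta$-torsor. Each of them is a union of parts and contains fewer minimal balls than $\gd$, and all but finitely many are single parts. By induction we get type (T2). Only $\rho$, the partition and the labels were used.
\end{proof}

\begin{lem}\label{compare}
Suppose that $X$ is a $1$-set over $E$ for each of two maps $y,y':X\to\VF$, with the same weights. Given finitely many reductions $X/Z'$ for $y'$, there is a reduction $X/Z$ for $y$ that refines them all, such that the maps $X/Z\to X/Z'$ are tree maps.
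\end{lem}
\begin{proof}
By (D2), each of $y$, $y'$ takes finitely many values on each fibre of the other. Let $(S',\iota')$ be one of the given presentations. Choose a presentation $(S,\iota)$ for $y$ such that the coordinates of a point $s$ above $a$ include those of all points of $S'$ above $y'(X_a)$. Take $Z$ large, containing $y(y'^{-1}(Z'))$.

Consider a piece $Q$ given by $(D,r)$. By (D1), a fixed selection of coordinates gives a Nash map $\varphi$ from $D$ into a single disc $D'$ of $S'$, and a constant $r'$, with $\iota_s^{-1}(r)=\iota'^{-1}_{\varphi(s)}(r')$. So $Q$ lies in the piece $Q'$ given by $(D',r')$. Let $N':Q'\to\MM$ be as in \eqref{rho}. Then $N'(Q)$ is the image of the nonconstant Nash function $N'\circ\varphi$. It is an open ball, and \eqref{label} gives it a label that depends only on $y$, the label of $y(Q)$ and the function $\rho$ of $Q'$. Apply Lemma~\ref{subdivide}.
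\end{proof}

\begin{lem}\label{treequot}
If a finite group $H$ acts on a $\gamma$-tree $T$ preserving its structure, then $T/H$ is canonically a $\gamma$-tree, and its centres are the orbits of centres.
\end{lem}
\begin{proof}
The action is trivial in types (T0) and (T1). In type (T2), it is trivial on $\RV^{(\gamma,\delta)}$, and on $\Lambda$ it is by translations from a finite subgroup $W$ of $V_\delta$. The additive map
\[
v\longmapsto\Bigl(\prod_{w\in W}(v-w)\Bigr)^{1/|W|}
\]
identifies $V_\delta/W$ with $V_\delta$. So $\Lambda/H$ is a $V_\delta$-torsor. Its fibre above the orbit of $c$ is $T_c/H_c$, which is a $\delta$-tree by induction.
\end{proof}

\begin{lem}\label{treezero}
If $T\to Y$ is a tree map of $0$-sets over $F$, then $[T]\sim[Y]$ modulo $\isp$.
\end{lem}
\begin{proof}
By compactness we may work above one $u\in Y$ for which $T_u$ is not a singleton. Then $T_u$ has infinitely many elements of weight $\wt(u)$, so $\dim(u/F)<\wt(u)$. Hence we may blow up, in this weight, any finite set algebraic over $u$.

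We show by induction that a $\gamma$-tree, definable over a tuple $u'\supseteq u$ from $\RV_\infty$ algebraic over $u$, is related to $B_\gamma=\RV^{>\gamma}\cup\{\infty\}$ by $u'$-definable bijections and such blowups. This is enough, since $B_0$ is the blowup of a singleton. In type (T0), blow up and multiply by the label. Type (T1) is trivial.

In type (T2), we first find a $u'$-definable point of $\Lambda$. All but finitely many points of $\Lambda$ are elements of the tree, so by (D5) one of these, say $c$, is algebraic over $u'$. Let $\Delta$ be the finite group induced by the automorphisms over $u'$ on the coordinates of the conjugates of $c$. Let $k'$ be the subfield of $k$ definable over $u'$ and these coordinates. The kernel of the action of $\Delta$ on $k'$ embeds in a power of $k^\times$, through the quotients $\sigma(r)/r$ of coordinates. So its order is prime to $p$, and some $a\in k'$ has $\sum_{\sigma\in\Delta}\sigma a=1$. The affine combination $o=\sum_\sigma\sigma(a)\sigma(c)$ is $u'$-definable.

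Identify $\Lambda$ with $V_\delta$ by means of $o$. By induction, the fibre above $o$ is related to $B_\delta$. So is each of the finitely many other fibres that are not singletons. For such a fibre, above $c\ne o$, the label $c-o$ relates $B_\delta$ to a singleton. The whole tree is therefore related to
\[
\RV^{(\gamma,\delta)}\sqcup\vrv^{-1}(\delta)\sqcup B_\delta=B_\gamma.\qedhere
\]
\end{proof}

For an $n$-set $X$ over $F$, reduce $n$ times, and let $\int X\in\gsk\RV[*]/\isp$ be the class of the resulting weighted set.

\begin{prop}\label{welldef}
The class $\int X$ does not depend on the choices. If $T\to Y$ is a tree map of $n$-sets over $F$, then $\int T=\int Y$.
\end{prop}
\begin{proof}
We do induction on $n$, the case $n=0$ being Lemma~\ref{treezero}. By Lemma~\ref{compare} and compactness, any two reductions of $X$ receive tree maps from a third. This proves the first assertion.

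For the second, work above $b\in\VF^{n-1}$ and present $T_b$ and $Y_b$ on the same cover. Take $Z$ so large that the map and the tree structures, transported by $\iota_s$, are constant on each disc. Let a piece of $Y_b$ be given by $(D,r)$, with stabilizer $H$. Then $H$ acts on the tree $T_r$ preserving its structure, and the pieces of $T_b$ above the given one form the set $T_r/H$. By Lemma~\ref{treequot}, the map of reductions is a tree map. The inductive hypothesis applies.
\end{proof}

\section{Changing the order of integration}\label{s:fubini}

Let $X$ be a $2$-set over $E$ with coordinates $(x,y)$, and fix a presentation $(S,\iota)$ with group $G$. The lines $x=a$ are \emph{vertical}. We call a curve $\Sigma=\{g=0\}$ over $E$ \emph{vertically large} if $S$ is smooth of pure dimension two above its complement and, for all but finitely many $a$, the following hold:
\begin{itemize}
\item $\Sigma_a$ is admissible for $X_a$, and Proposition~\ref{curve} applies to it;
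\item the members of $\mathcal Z_a$, their differences, and the polynomials that control the images and transition maps of $\iota$ by (D1) are regular on $(S_a)_{\Sigma_a}$, and zero or nowhere zero on each component.
\end{itemize}

For such a curve apply Lemma~\ref{family}, listing these functions and the functions $y-c$ for $c\in\Sigma_a$. We get a cover $B$ of the $x$-line, on which names give a presentation of the vertical reduction of $X$. Let $Z_x$ be a large labelled set, so that it contains the exceptional $a$, it is admissible for this presentation, and the members of $\mathcal G$ are zero or invertible on the discs of $B$.

Let $\ga$ be any open ball disjoint from $Z_x$, let $D\cong\MM$ be a disc of $B$ above it, and let $\nu$ be a name. The image $P\sub S$ of the finite-to-one Nash map $\Psi:D\times\MM\to S$ is a \emph{vertical $\Sigma$-cell} above $\ga$. It is the union of the \emph{vertical discs} $\Psi(q,\MM)$. Cells have the following properties.
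\begin{itemize}
\item[(C1)] The cells above $\ga$ partition the part of $S$ where $x\in\ga$ and $g\ne0$, and $G$ permutes them. Every Nash map from a polydisc into this part lands in a single cell.
\item[(C2)] Reduce $X$ first in $y$, using $\Sigma$, and then in $x$, using $Z_x$. Away from $\Sigma$ and $Z_x$, the resulting parts of $X$ are the sets $\{\iota_s^{-1}(r):s\in P\}$, where $P$ is a cell above a ball next to $Z_x$.
\item[(C3)] There are a Nash function $h$ on $D$ and a $t\in\RV$ such that $y$ maps $\Psi(q,\MM)$ onto the \emph{vertical ball} $h(q)+\rv^{-1}(t)$, which is next to $\Sigma_{x(q)}$.
\end{itemize}
The partition in (C1) comes from Lemma~\ref{family}(1). By (N3), $\rv(g)$ is constant on each cell and along the given Nash map. Only finitely many cells share a value of $\rv(g)$, as one sees in one vertical fibre. So Lemma~\ref{connected} gives the rest of (C1). Property (C2) is the definition of pieces. For (C3), each $y-c$ is invertible along $\Psi$, and we take for $h$ a root $c$ with $\vv(y-c)$ maximal.

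Horizontal largeness, cells, discs and balls are defined symmetrically.

\begin{prop}\label{swap}
There is a finite $E$-definable partition of $X$ such that, for each part, some double reduction in one order and some double reduction in the other order are related by a tree map.
\end{prop}
\begin{proof}
By compactness and Lemma~\ref{hasse}, the nonzero Hasse derivatives, in both variables, of a suitable polynomial define a curve $\Sigma$ that is large in both directions. We make the following choices in order. Take $Z_y$ as above for the horizontal $\Sigma$-cells, and put $\Sigma_1=\Sigma\cup\{y\in Z_y\}$. Take $Z_x$ for the vertical $\Sigma_1$-cells, and put $\Sigma_2=\Sigma_1\cup\{x\in Z_x\}$. Both new curves are large in both directions.

Consider first the part of $X$ above $\Sigma_2$. Above the horizontal or the vertical lines, the two orders give the same reduction. Above the rest of the curve, the first reduction changes nothing in either order, and Lemma~\ref{compare} applies.

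Let $X^\circ$ be the part of $X$ above the complement of $\Sigma_2$. Let $Y$ be its double reduction by $\Sigma_1$ and $Z_x$, and let $X'$ be its horizontal reduction by $\Sigma_2$. Fix an element of $Y$. It is given by a vertical $\Sigma_1$-cell $P=\Psi(D\times\MM)$, above a ball $\ga$ next to $Z_x$, and by some $r$. As a subset of $X$ it is $P/H$, where $H$ is the stabilizer of $r$ in $G_P$. By (C3),
\[
\gb:=y(P)=h(D)+\rv^{-1}(t)
\]
is an open ball. It is disjoint from $Z_y$. So, by (C1), $P$ lies in a horizontal $\Sigma$-cell $P'=\Psi'(D'\times\MM)$ above $\gb$.

\begin{claim}
The cell $P$ is a union of horizontal $\Sigma_2$-discs, so that $P/H$ is the union of a set $Q\sub X'$ of pieces. There are a disc $D^*$ above $\gb$ in a parametrically defined cover of the $y$-line, a subgroup $H^*$ of its stabilizer, and a Nash map $\varphi:D^*\to P$ commuting with $y$, which induces a bijection $D^*/H^*\to Q$. Moreover $\gb$ has a label such that both the label and the function $\rho$ on $Q$ given by \eqref{rho} depend only on the element of $Y$.
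\end{claim}

\emph{Case 1: $\gb$ strictly contains the vertical balls of $P$.} The horizontal balls of $P'$ all have the same radius. Suppose that one of those meeting $P$ contains $\ga$. Then all those meeting $P$ do, and $\ga\times\gb$ is disjoint from $\Sigma_1$. This contradicts the maximality of the vertical balls. So the horizontal balls of $P'$ that meet $P$ lie inside $\ga$.

Write the horizontal balls of $P'$ as $h'(q)+\rv^{-1}(t')$ with $q\in D'$. Such a ball lies inside $\ga$ exactly when $h'(q)\in\ga$. The set $h'^{-1}(\ga)$ is a finite union of open subballs of $D'$, and it maps onto $\gb=y(P)$. By (N2) it is all of $D'$. Hence $x(P')\sub\ga$, and (C1) gives $P'=P$. The horizontal $\Sigma$-discs of $P$ are also $\Sigma_2$-discs, because $\ga$ misses $Z_x$. So we may take $D^*=D'$ and $\varphi=\Psi'(\cdot,0)$, with $H^*$ the stabilizer of the name of the horizontal piece.

Here $\gb=h(D)$, and we label it by the leading coefficient of $h$ in a normalized coordinate of $D$. Suppose that $(D_1,\nu_1,h_1)$ describes the same cell. By Lemma~\ref{family}(1), some $\sigma$ in the group of $B$ carries $D$ to $D_1$ and matches the vertical discs. Then $\vv(h-h_1\circ\sigma)\ge\vrv(t)>\rad(\gb)$, so the leading coefficients agree. Translating $P$ by $G$ does not affect them. Thus the label is canonical, and so is $\rho$.

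\emph{Case 2: all vertical balls of $P$ equal $\gb$.} Then $\ga\times\gb$ is disjoint from $\Sigma_2$, and the horizontal $\Sigma_2$-balls meeting $P$ are equal to $\ga$. By (C1), the horizontal $\Sigma_2$-discs that meet $P$ lie in $P$. If $\gb$ is next to $Z_y$, it already has a label. Otherwise it has the label of Lemma~\ref{hasse}, which is constant on $P$ by (N3).

By Lemma~\ref{family}(1), the vertical discs of $P$ have a common stabilizer $H_v\le G$. We show that the horizontal $\Sigma_2$-discs of $P$ have a common stabilizer too. Let $G_1$ be the common stabilizer of the discs $\Psi'(q,\MM)$, and $w$ their coordinate. For $1\ne\sigma\in G_1$, the function $w\circ\sigma-w$ is a constant multiple of a listed function. So it has a constant value $\delta_\sigma$ on $P'$. Put $\delta_1=\infty$. The radius $\gamma$ of the image of $x$ on these discs and its degree $e|G_1|$ are independent of $q$, by (C3). Weierstrass preparation gives
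\[
\vv(x(s')-x(s))=\gamma+e\sum_{\sigma\in G_1}\vv(w(s')-w(\sigma s)).
\]
So the subdisc above $\ga$ through a point $s\in P$ has radius $\epsilon$ in the coordinate $w$, where $\gamma+e\sum_\sigma\min(\epsilon,\delta_\sigma)=\rad(\ga)$. Its stabilizer is $H_h=\{\sigma\in G_1:\delta_\sigma>\epsilon\}$, which does not depend on $s$. In particular $H_v$ and $H_h$ are normal in $G_P$.

Let $L$ be one of these horizontal discs. The set of $q\in D$ such that $\Psi(q,\MM)$ meets $L$ maps onto $\ga$. By Lemma~\ref{generic}, there is an $a\in\ga$ such that $L$ meets every vertical disc of $P$ above $a$. These vertical discs form one $G_P$-orbit, and the points of $L$ above $a$ form one $H_h$-orbit. Therefore
\[
G_P=H_hH_v.
\]
It follows that every vertical disc of $P$ meets every horizontal one. Take for $D^*$ any vertical disc $\Psi(q,\MM)$, for $\varphi$ the inclusion, and put $H^*=H_v\cap HH_h$. Since $G$ acts simply transitively on the fibres of $S$, the map $D^*/H^*\to Q$ is bijective.

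It remains to see that the resulting function $\rho_q$ on $Q$ does not depend on $q$. Now let $w$ denote the second variable of $\Psi$. By (N3) we have $y\circ\Psi=b_0+\lambda f$, where $\gb=b_0+\lambda\MM$ and $f\in A_2$. The reduction of $f(q,\cdot)$ is nonzero and independent of $q$. So one constant multiple of $w$ is normalized for all $q$.

Fix $\xi\ne\xi'$ in $Q$, and let $C_\xi$ and $C_{\xi'}$ be their preimages in $D\times\MM$. For data of a fixed shape, the constancy of $\rho_q(\xi,\xi')$ is a first-order assertion. As in Lemma~\ref{connected}, we check it with Berkovich spaces over a complete field of rank one. By Weierstrass preparation the curve $\{y\circ\Psi=y(\xi)\}$ is finite and flat over $D$. It is mapped into a finite disjoint union of horizontal discs, which are open, and $C_\xi$ is the preimage of some of them. So $C_\xi$ is open and closed in this curve, hence finite and flat over $D$. The same holds for $C_{\xi'}$.

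The norm of $w-w'$ from $C_\xi\times_DC_{\xi'}$ to $D$ is thus an analytic function without zeros on an open disc. So it has constant $\rv$. By \eqref{rho}, its $\rv$ at $q$ is a constant times $\rho_q(\xi,\xi')^m$. The exponent $m$ is $|H^*|$ times the square of an inseparable degree, hence a power of $p$. Therefore $\rho_q(\xi,\xi')$ is constant, and the claim is proved.

\medskip
By the claim there is a definable map $X'\to Y$ whose fibres are the sets $Q$. Choose a labelled set $Z_y'\supseteq Z_y$ for the horizontal $\Sigma_2$-cells, so large that this map is constant on pieces. Let $T=X'/Z_y'$. We show that $T\to Y$ is a tree map.

Consider a piece of $X'$ that lies in $Q$, above a ball $\gb'$ next to $Z_y'$. Then $\gb'\sub\gb$. The preimage of $\gb'$ in $D^*$ is a finite union of subdiscs $D''$. Their images in $Q$ are equal or disjoint, and each maps onto $\gb'$. By (C1) and (C2) for horizontal $\Sigma_2$-cells, applied to the restriction of $\varphi$ to $D''$, each image lies in a single piece. By Lemma~\ref{generic}, a piece cannot contain two disjoint parametrically definable subsets that both map onto $\gb'$. So the pieces above $\gb'$ are exactly the images of the subdiscs $D''$.

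The bijection $N:Q\to\MM$ of \eqref{rho} therefore carries each piece to a point or to an open ball $N(D'')$. By \eqref{label}, this ball has a label that depends only on $\rho$, on $y$ and on the label of $\gb'$. All these data are given by formulas and are independent of the auxiliary parameters, so they are $E$-definable. The singleton pieces have weight one less than the element of $Y$, and the others have the same weight. Lemma~\ref{subdivide} completes the proof.
\end{proof}

\begin{thm}\label{fubini}
The integral of an $n$-set over $F$ is unchanged by permuting the coordinates of $\VF^n$.
\end{thm}
\begin{proof}
It is enough to transpose two adjacent coordinates. After reducing in the later coordinates, we may assume that they are the last two. Apply Proposition~\ref{swap} over $F(b)$ for each $b\in\VF^{n-2}$. By compactness the partitions, the reductions and the tree maps can be chosen uniformly. The integral is additive, so Proposition~\ref{welldef} gives the result.
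\end{proof}

\section{The isomorphism and the motivic volume}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{main:int}]
Suppose first that $F$ is tame. An object $X$ of $\VF_*$, with a definable finite-to-one map $x:X\to\VF^n$ and all weights zero, is an $n$-set. Let $x'$ be another such map. By (D2), $x'$ takes finitely many values on each fibre of $x$. So, for the map $(x,x')$, the reductions in the coordinates $x'$ change nothing, and the integral is that for $x$. By Theorem~\ref{fubini} it is also that for $x'$. Hence $\int X$ depends only on the isomorphism class of $X$.

The integral is additive. It is multiplicative, because in a product one may reduce the second factor and then the first, using products of pieces with singletons. For $\LL(U,f)$, the trivial cover and $Z=\{0\}$ are admissible at every stage, and the final reduction is $U$ in weight $n$. Thus $\int\LL\mathbf U=[\mathbf U]$, which gives surjectivity.

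In general, take $F$ perfect and henselian, and let $F_1$ be a maximal purely wild extension. Then $F_1$ is tame, its residue field is purely inseparable over that of $F$, and its value group is $p$-torsion over that of $F$ \cite{KPR,Kuh}. So every element of $\rv(F_1)$ is $F$-definable. By (D1), the fields $F$ and $F_1$ have the same category $\RV[*]$. Compose the extension of parameters with the integral over $F_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (3). By Corollary~\ref{step1} and Proposition~\ref{step2}, $\LL$ induces a surjective semiring homomorphism. It factors through $\isp$, since $1+\MM\cong\MM$. By Theorem~\ref{main:int} the induced map has a left inverse. This proves (2), and (2) implies (1).

Assume (1). By Proposition~\ref{mixed}, $F$ has characteristic $p$. Let $c\in F^\alg$. The finite set of its conjugates is isomorphic to a lift, which must be the lift of a set of weight $0$. So $c$ is definable over $F\cup\rv(F^\alg)$, and $F$ is tame.
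\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:vol}]
Let $\chi'$ be the bounded Euler characteristic of definable subsets of $\Gamma^m$ \cite[Section~9]{HK}. It is additive, multiplicative and invariant under definable bijections. It is $1$ on a point and $0$ on $\Gamma^{>0}$.

Let $U\sub\RV^m$ be definable; coordinates equal to $\infty$ are removed by a partition. Each fibre $U_\gamma=U\cap\vrv^{-1}(\gamma)$ is a translate of a constructible subset of a torus. By quantifier elimination, $U$ is defined by conditions on finitely many monomials. Partition $\Gamma^m$ into sets $\Delta$ on which the order relations among the values of these monomials and $0$ are fixed. On each $\Delta$, the fibres are translates of one constructible set $U_\Delta$ over $k_F$. Put
\[
e(U)=\sum_\Delta\chi'(\Delta)[U_\Delta]\in\mathbf K^{\mathrm{uh}}(k_F).
\]
This is additive and multiplicative. It is also invariant under definable bijections. Indeed, a definable map from a constructible set over $k$ to $\Gamma$ has finite image. So the image of the graph under $\vrv$ is finite-to-one over the images of the source and the target, and both sums equal the sum for the graph. Since $e(\RV^{>0})=0$, the map $e$ factors through $\isp$. Let $\Vol=e\circ\int$, where a variety is regarded as a definable set by means of an affine partition.

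Let $\mathcal X$ be smooth and proper over $\OO_F$, of relative dimension $n$. The points of its generic fibre form the set $\mathcal X(\OO)$. Locally $\mathcal X$ is \'etale over a split torus. So by Hensel's lemma $\mathcal X(\OO)$ is isomorphic to a lift of the special fibre, in weight $n$. This proves (1).

For (2), consider weighted sets with all weights at most $n$. This condition is preserved by blowups and their inverses. Define $e_n$ by the formula for $e$, using only the part of weight $n$, and replacing $[U_\Delta]$ by the formal sum of the $k_F$-isomorphism classes of the perfect closures of the function fields of its $n$-dimensional components. As before, $e_n$ is additive and invariant under definable bijections. It is invariant under blowups, because the centre has dimension less than $n$ and $\chi'(\Gamma^{>0})=0$.

The integral of a variety of dimension less than $n$ has all weights less than $n$. So $e_n\circ\int$ is a birational invariant of $n$-dimensional varieties. On the generic fibre of $\mathcal X$, its value is the class of the perfect closure of the function field of the special fibre. This proves the first assertion of (2). For the last one, compare $\mathcal X\times\mathbb P^m$ with a projective space.
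\end{proof}

\end{document}
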